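\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\def\rr{\mathbb{R}}
\def\nn{\mathbb{N}}
\def\zz{\mathbb{Z}}
\def\cx{\mathcal{X}}
\def\ls{\lesssim}
\def\ez{\varepsilon}
\def\wz{\widetilde}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\bf\Large Optimal Distortion Exponent for Snowflake Embeddings of
Doubling Metric Spaces into Euclidean Spaces of Bounded Dimension
\footnotetext{2020 {\it Mathematics Subject Classification}.
Primary 30L05; Secondary 46B85, 46E36, 51F30.\endgraf
{\it Key words and phrases.} doubling metric space, Assouad embedding,
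snowflake, distortion, dimension reduction, difference.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1cm}

\begin{center}
\begin{minipage}{12cm}
{\small {\bf Abstract}\quad This article determines the optimal exponent of
the distortion in Assouad's embedding theorem when the dimension of the
target may not depend on the snowflaking. For any $\theta>1/2$, the
$(1-\ez)$-snowflake of any $K$-doubling metric space is shown to embed into
$\rr^N$ with distortion $O(\ez^{-\theta})$, where $N$ depends only on $K$ and
$\theta$. Naor and Neiman had obtained this for $\theta>1$, and it is false
for $\theta<1/2$. The endpoint distortion $O(\ez^{-1/2})$ is reached in
dimension polylogarithmic in $1/\ez$; whether bounded dimension suffices at
the endpoint is left open. As an application, any $n$-point doubling metric
space embeds into a Euclidean space of bounded dimension with distortion
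$O((\log n)^\theta)$ for any $\theta>1/2$. No smooth or group structure is
used.}
\end{minipage}
\end{center}

\section{Introduction}\label{s1}

In 1983, Assouad \cite{a83} proved that a metric space with a
finite-dimensional covering behavior can be realized inside a Euclidean
space, once its metric is raised to a power less than one. We begin with the
two notions that enter this theorem.

\begin{definition}\label{d-doub}
Let $K\in[2,\infty)$. A metric space $(\cx,d)$ is said to be
\emph{$K$-doubling} if, for any $x\in\cx$ and $r\in(0,\infty)$, the ball
$B(x,2r):=\{y\in\cx:\ d(x,y)<2r\}$ can be covered by at most $K$ balls of
radius $r$. We write $\omega:=\log_2K$.
\end{definition}

Every metric space that carries a doubling measure is doubling in this sense;
see \cite{cw71}.

\begin{definition}\label{d-dist}
Let $\ez\in[0,1)$, $N\in\nn$, and $\Lambda\in[1,\infty)$. The \emph{snowflake}
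$(\cx,d^{1-\ez})$ is said to \emph{embed into $\rr^N$ with distortion
$\Lambda$} if there exists a map $F:\ \cx\to\rr^N$ such that, for any
$x,\ y\in\cx$,
\begin{equation}\label{e-dist}
[d(x,y)]^{1-\ez}\le|F(x)-F(y)|\le\Lambda[d(x,y)]^{1-\ez}.
\end{equation}
\end{definition}

Assouad's theorem provides such an embedding for any $K$-doubling space and
any $\ez\in(0,1)$, with $N$ and $\Lambda$ depending only on $K$ and $\ez$.
The value $\ez=0$ has to be excluded; see \cite{lp01} and, for subsets of
Hilbert space, the recent preprint \cite{o26}. As $\ez\to0$, the classical
construction gives distortion of order $\ez^{-1/2}$ in dimension of order
$1/\ez$. This distortion cannot be improved, even for embeddings into Hilbert
space; see Lee et al.\ \cite{lmn05} and, for the Heisenberg group, Austin et
al.\ \cite{ant13}.

Naor and Neiman \cite{nn12} discovered that the dimension need not grow. For
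any $\delta\in(0,1]$, they obtained an embedding with
$$
N\ls\frac{\log K}{\delta}\quad\text{and}\quad
\Lambda\ls\left(\frac{\log K}{\ez}\right)^{1+\delta}.
$$
David and Snipes \cite{ds13} later gave a deterministic proof that $N$ can be
taken independent of $\ez$. Naor and Neiman asked whether bounded dimension is
compatible with distortion of order $\ez^{-1/2}$. Tao \cite{t21} showed that
it is for the Heisenberg group, and Ryoo \cite{r22} extended this to all
Carnot groups. Both proofs are Nash--Moser iterations and depend on the smooth
structure of the group. For general doubling spaces, to the best of our
knowledge, no exponent below $1$ was known in bounded dimension.

The same gap appears for finite spaces. Gupta et al.\ \cite{gkl03} proved that
an $n$-point doubling space embeds into Hilbert space with distortion
$O(\sqrt{\log n})$, and that this is sharp. In bounded dimension, Abraham et
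al.\ \cite{abn08} obtained distortion $O((\log n)^{1+\delta})$. Tradeoffs in
growing dimension can be found in \cite{abn08,cgt10}.

The purpose of this article is to close the gap between the exponents $1/2$
and $1$. We prove the following for any $K$-doubling space and any
$\ez\in(0,1/2]$ (see Theorems \ref{t-main} and \ref{t-fin} below).
\begin{enumerate}
\item[(a)] For any $\theta>1/2$, the snowflake $(\cx,d^{1-\ez})$ embeds with
distortion $O(\ez^{-\theta})$ into $\rr^N$, where $N$ depends only on $K$ and
$\theta$.
\item[(b)] It embeds with distortion $O(\ez^{-1/2})$ in dimension
$O([\log(1/\ez)]^{\omega+3})$.
\item[(c)] If $\cx$ has $n$ points and $\theta>1/2$, then $(\cx,d)$ embeds with
distortion $O((\log n)^\theta)$ into $\rr^N$, where $N$ depends only on $K$
and $\theta$.
\end{enumerate}
Thus, the infimum of the admissible exponents in bounded dimension is $1/2$.
We do not prove that this infimum is attained, so the question of Naor and
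Neiman is answered for general doubling spaces up to an arbitrarily small loss
in the exponent, but not at the endpoint.

One step of our proof resembles the way in which Wang et al.\ \cite{whyy} estimate
differences of functions on spaces of homogeneous type. They expand a function
over scales and reference points, and cut the expansion of $f(x)-f(y)$ at the
scale $d(x,y)$. The coarse terms are controlled by their regularity and the
fine terms by their size, with no need for reverse doubling (see the proof of
\cite[Proposition 4.6]{whyy}). The upper bound in \eqref{e-dist} is a
difference estimate of this kind, with smoothness $1-\ez$ and $p=q=\infty$. In
that case about $1/\ez$ coarse terms have comparable size, and the triangle
inequality produces the exponent $1$.

We use a similar splitting but change the way the coarse terms are added. Two
$\lambda$-Lipschitz maps living at well separated scales can be merged into
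one whose Lipschitz constant is about $\sqrt2\lambda$, provided that the finer
map is first multiplied by a suitable field of matrices. The determinants of
these matrices have a lower bound \emph{independent of $N$}. We merge $T$
scales along a binary tree, so each scale meets at most $\log_2T$ such
matrices. The geometric mean of the singular values of their product is then
at least $T^{-O(1/N)}$, and this is enough to keep points apart.

Several ingredients come from earlier work. Splitting the scales into residue
classes goes back to \cite{a83}. Choosing the maps from coarse to fine scales
by the Lov\'asz local lemma follows \cite{abn08,nn12}. Making successive
increments orthogonal in bounded dimension is the strategy of \cite{t21}.
Reducing the dimension at a single scale of a doubling space is familiar from
\cite{gk15}, and the binary schedule resembles the logarithmic method of
Bentley and Saxe \cite{bs80}. What we believe to be new is the merging with
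controlled determinant and its use in such a schedule.

The rest of the article is arranged as follows.

In Section \ref{s2}, we collect facts on nets and partitions of unity, and
recall the local lemma.

In Section \ref{s3}, we show how to merge two Lipschitz maps and how to
separate points at one scale.

In Section \ref{s4}, we combine these two steps to embed snowflakes, and
Section \ref{s5} deals with finite spaces.

We end this section by fixing some notation. Let $\nn:=\{1,2,\ldots\}$. The
symbol $|\cdot|$ stands for the Euclidean norm, $\|\cdot\|$ for the operator
norm of a matrix, and $I$ for the identity matrix. For a vector- or
matrix-valued map $f$ on $\cx$, we denote by $\|f\|_\infty$ and $\Lip(f)$ its
supremum norm and its Lipschitz constant, and we set
$\Delta_{x,y}f:=f(x)-f(y)$. Products of such maps are taken pointwise, so that
\begin{equation}\label{e-prod}
\Lip(fg)\le\|f\|_\infty\Lip(g)+\Lip(f)\|g\|_\infty.
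\end{equation}
From now on, $a\ls b$ means that $a\le Cb$ with $C$ depending only on $K$.
For any $a\in\rr$, let $a_+:=\max\{a,0\}$ and let $\lceil a\rceil$ be the
least integer not less than $a$.

\section{Preliminaries}\label{s2}

A set is \emph{$r$-separated} if its distinct points are at distance at least
$r$ from each other. An \emph{$r$-net} of a set $E$ is a maximal $r$-separated
subset of $E$. Every point of $E$ is at distance less than $r$ from such a
net.

\begin{lemma}\label{l-count}
Let $(\cx,d)$ be $K$-doubling, $x\in\cx$, and $0<r\le R<\infty$. Then any
$r$-separated set $Z\subset\{y\in\cx:\ d(x,y)\le R\}$ satisfies
\begin{equation}\label{e-count}
\#Z\le(8R/r)^\omega.
\end{equation}
\end{lemma}

\begin{proof}
Choose $m\in\nn$ with $4R/r\le2^m<8R/r$. The ball $B(x,2R)$ is covered by at
most $K^m=2^{m\omega}$ balls of radius $r/2$, and each of them contains at
most one point of $Z$.
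\end{proof}

Property \eqref{e-count} is the only consequence of doubling that we need, and
it passes to subsets. In the rest of this section and in Section \ref{s3},
$(\cx,d)$ is a \emph{finite} metric space satisfying \eqref{e-count}.

\begin{lemma}\label{l-pu}
Let $\rho\in(0,\infty)$ and let $Z$ be a $\rho$-net of $\cx$. Then there exist
non-negative functions $\{\chi_z\}_{z\in Z}$ such that
$\sum_{z\in Z}\chi_z=1$, $\chi_z$ vanishes outside $B(z,2\rho)$, and, for any
$x,\ y\in\cx$,
\begin{equation}\label{e-pu}
\sum_{z\in Z}|\chi_z(x)-\chi_z(y)|\le4K^4\frac{d(x,y)}{\rho}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi_z:=(2-d(\cdot,z)/\rho)_+$ and $\varphi:=\sum_{z\in Z}\varphi_z$.
Then $\varphi\ge1$, and we define $\chi_z:=\varphi_z/\varphi$. By
\eqref{e-count}, at most $16^\omega=K^4$ of the functions $\varphi_z$ are
non-zero at any given point. Therefore,
$$
\sum_{z\in Z}|\Delta_{x,y}\chi_z|
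\le\frac{2}{\varphi(x)}\sum_{z\in Z}|\Delta_{x,y}\varphi_z|
\le4K^4\frac{d(x,y)}{\rho},
$$
as desired.
\end{proof}

The next lemma is the symmetric form of the Lov\'asz local lemma; see, for
instance, \cite[Corollary 5.1.2]{as08}.

\begin{lemma}\label{l-lll}
Consider finitely many events, each of which is determined by some members of
a given family of independent random variables. Assume that each event has
probability at most $p$ and shares variables with at most $m$ of the events,
itself included. If $epm\le1$, then, with positive probability, none of the
events occurs.
\end{lemma}

\section{Merging and separation for Lipschitz maps on doubling metric
spaces}\label{s3}

This section contains the two steps of the construction. For any
$\eta\in(0,1/8]$, let
\begin{equation}\label{e-xi}
\xi:=\frac{\eta}{4K^4}\quad\text{and}\quad
D:=\left(\frac{24}{\xi}\right)^\omega.
\end{equation}
The point of the first proposition is that $D$ does not depend on $N$.

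\begin{proposition}\label{p-merge}
Let $\eta\in(0,1/8]$, $N\in\nn$, and $\lambda,\ \rho\in(0,\infty)$. Let
$\Phi:\ \cx\to\rr^N$ satisfy $\Lip(\Phi)\le\lambda$. Then there exist maps
$\wz\Phi:\ \cx\to\rr^N$ and $W:\ \cx\to\rr^{N\times N}$ such that
\begin{enumerate}
\item[{\rm(i)}] $\|\wz\Phi-\Phi\|_\infty\le\xi\lambda\rho$ and
$\Lip(\wz\Phi)\le2\lambda$;
\item[{\rm(ii)}] $\|W\|_\infty\le1$, $\Lip(W)\le4K^4/\rho$, and
$\det W(x)\ge\eta^D$ for any $x\in\cx$;
\item[{\rm(iii)}] for any $\Theta:\ \cx\to\rr^N$ with $\Lip(\Theta)\le\lambda$
and $\|\Theta\|_\infty\le\xi\lambda\rho$,
$$
\Lip\big(\wz\Phi+W\Theta\big)\le\sqrt2\,(1+3\eta)\lambda.
$$
\end{enumerate}
\end{proposition}

Its proof relies on the following fact from linear algebra.

\begin{lemma}\label{l-mat}
Let $\eta\in(0,1)$, let $\Pi$ be a symmetric $N\times N$ matrix with
eigenvalues in $[0,1]$, and let $W:=I-(1-\eta)\Pi$. Then $\|W\|\le1$,
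$\det W\ge\eta^{\tr\Pi}$, and, for any $u,\ v\in\rr^N$,
\begin{equation}\label{e-pyth}
|\Pi u+Wv|\le(1+\eta)\left(|u|^2+|v|^2\right)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
If $a$ is an eigenvalue of $\Pi$, then the corresponding eigenvalue of $W$ is
$b:=(1-a)+a\eta\le1$. The inequality of arithmetic and geometric means gives
$b\ge\eta^a$, which proves the first two assertions. The square of the norm of
the operator $(u,v)\mapsto\Pi u+Wv$ equals $\|\Pi^2+W^2\|$. Since
$a^2+b^2\le(a+b)^2\le(1+\eta)^2$, we obtain \eqref{e-pyth}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-merge}]
Let $Z$ and $\{\chi_z\}_{z\in Z}$ be as in Lemma \ref{l-pu}. For any $z\in Z$,
choose a $\xi\rho$-net $Y_z$ of $B(z,3\rho)$. By \eqref{e-count}, we have
$\#Y_z\le D$. Let $P_z$ be the orthogonal projection of $\rr^N$ onto the span
of $\{\Phi(y)-\Phi(z):\ y\in Y_z\}$, and let
$$
\Phi_z(x):=\Phi(z)+P_z[\Phi(x)-\Phi(z)],\qquad x\in\cx.
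$$
If $x\in B(z,3\rho)$ and $y\in Y_z$ satisfies $d(x,y)<\xi\rho$, then
\begin{equation}\label{e-loc}
|\Phi(x)-\Phi_z(x)|=|(I-P_z)[\Phi(x)-\Phi(y)]|\le\xi\lambda\rho.
\end{equation}
Define
$$
\wz\Phi:=\sum_{z\in Z}\chi_z\Phi_z,\qquad
\Pi:=\sum_{z\in Z}\chi_zP_z,\qquad W:=I-(1-\eta)\Pi.
$$
The first estimate in (i) follows from \eqref{e-loc}. Each matrix $\Pi(x)$ is a
convex combination of orthogonal projections of rank at most $D$. Hence, it is
symmetric, its eigenvalues lie in $[0,1]$, and $\tr\Pi(x)\le D$. Lemma
\ref{l-mat} and \eqref{e-pu} now give (ii).

To prove (iii), let $x,\ y\in\cx$ and distinguish two cases.

{\it Case 1)} $d(x,y)>\rho$. In this case, since $4\xi\le\eta$,
$$
\big|\Delta_{x,y}(\wz\Phi+W\Theta)\big|
\le|\Delta_{x,y}\Phi|+2\|\wz\Phi-\Phi\|_\infty+2\|\Theta\|_\infty
\le(1+\eta)\lambda d(x,y).
$$

{\it Case 2)} $d(x,y)\le\rho$. In this case, using
$\Delta_{x,y}\Phi_z=P_z\Delta_{x,y}\Phi$ and
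$\sum_{z\in Z}\Delta_{x,y}\chi_z=0$, we write
\begin{align*}
\Delta_{x,y}(\wz\Phi+W\Theta)
&=\big[\Pi(x)\Delta_{x,y}\Phi+W(x)\Delta_{x,y}\Theta\big]\\
&\quad+\sum_{z\in Z}(\Delta_{x,y}\chi_z)[\Phi_z(y)-\Phi(y)]
+(\Delta_{x,y}W)\Theta(y)\\
&=:{\rm J}_1+{\rm J}_2+{\rm J}_3.
\end{align*}
By \eqref{e-pyth}, we have $|{\rm J}_1|\le\sqrt2\,(1+\eta)\lambda d(x,y)$. If
$\Delta_{x,y}\chi_z\ne0$, then $y\in B(z,3\rho)$. Thus, \eqref{e-loc} and
\eqref{e-pu} give
$$
|{\rm J}_2|\le4K^4\xi\lambda d(x,y)=\eta\lambda d(x,y).
$$
By (ii) and the bound on $\|\Theta\|_\infty$, the same estimate holds for
${\rm J}_3$.

The two cases together prove (iii). Taking $\Theta=0$ in (iii) and noting that
$\sqrt2\,(1+3\eta)<2$, we obtain the second estimate in (i).
\end{proof}

The second proposition separates points at one scale. It asks for a lower
bound on the determinant of the matrix weight, but not on its smallest
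singular value.

\begin{proposition}\label{p-sep}
Let $t\in[64K^4,\infty)$, $\sigma\in[2,t]$, and $N\in\nn$ satisfy
$\sigma^N\ge t^{15\omega}$, and let
\begin{equation}\label{e-tau}
\tau:=\frac{1}{16K^4\sigma^2}.
\end{equation}
Let $r\in(0,\infty)$, and let $G:\ \cx\to\rr^N$ and
$H:\ \cx\to\rr^{N\times N}$ satisfy
$$
\Lip(G)\le4t^2,\quad\|H\|_\infty\le1,\quad\Lip(H)\le\frac1r,\quad
\text{and}\quad\min_{x\in\cx}|\det H(x)|\ge\sigma^{-N}.
$$
Then there exists an $h:\ \cx\to\rr^N$ with $\Lip(h)\le1$ and
$\|h\|_\infty\le r/4$ such that, for any $x,\ y\in\cx$ with
$r\le d(x,y)\le\sigma r$,
$$
|\Delta_{x,y}(G+Hh)|\ge\tau r.
$$
\end{proposition}

\begin{proof}
Let $Z$ be an $r/4$-net of $\cx$ and, for any $z\in Z$, let
$\psi_z:=(1-2d(\cdot,z)/r)_+$. By \eqref{e-count}, at most $K^4$ of these
functions are non-zero at any given point. Let $\{v_z\}_{z\in Z}$ be
independent random vectors, each uniformly distributed in the ball of $\rr^N$
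with center $0$ and radius $r/(4K^4)$, and define
$$
h:=\sum_{z\in Z}\psi_zv_z.
$$
For any outcome, $\|h\|_\infty\le r/4$ and $\Lip(h)\le1$. By \eqref{e-prod}, it
follows that $\Lip(G+Hh)\le5t^2$.

Let $\zeta:=\tau/(10t^2)$ and let $Y$ be a $\zeta r$-net of $\cx$. For any
$x,\ y\in Y$ with $3r/4\le d(x,y)\le2\sigma r$, consider the event
$$
E_{x,y}:=\{|\Delta_{x,y}(G+Hh)|<2\tau r\}.
$$
It suffices to find an outcome for which none of these events occurs. Indeed,
suppose that $r\le d(x,y)\le\sigma r$, and move $x$ and $y$ to points of $Y$ at
distance less than $\zeta r$. The distance between the new points lies in
$[3r/4,2\sigma r]$, and the difference of $G+Hh$ changes by at most
$10t^2\zeta r=\tau r$.

We first estimate the probability of $E_{x,y}$. Choose $z\in Z$ with
$d(x,z)<r/4$. Then $\psi_z(x)>1/2$, while $d(y,z)>r/2$ and hence
$\psi_z(y)=0$. Therefore,
$$
\Delta_{x,y}(G+Hh)=\psi_z(x)H(x)v_z+u,
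$$
where $u$ is independent of $v_z$. Given $u$, the event $E_{x,y}$ confines
$v_z$ to the preimage of a ball of radius $2\tau r$ under a linear map whose
determinant is at least $(2\sigma)^{-N}$ in absolute value. Comparing volumes,
we find that
$$
\mathbb{P}(E_{x,y})\le
\left[\frac{2\sigma\cdot2\tau r}{r/(4K^4)}\right]^N
=\sigma^{-N}\le t^{-15\omega}.
$$

Next, we count the dependencies. The event $E_{x,y}$ is determined by those
$v_z$ with $z\in B(x,r/2)\cup B(y,r/2)$. If $E_{x',y'}$ shares one of these
variables, then both $x'$ and $y'$ are at distance at most
$4\sigma r+r\le5\sigma r$ from $x$. By \eqref{e-count}, the number of such
pairs is at most
$$
\left(\frac{40\sigma}{\zeta}\right)^{2\omega}
=\left(6400K^4\sigma^3t^2\right)^{2\omega}\le t^{14\omega},
$$
where we used $\sigma\le t$ and $6400K^4\le t^2$. Since $e\le t^\omega$, Lemma
\ref{l-lll} applies, and the proof is complete.
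\end{proof}

\section{Embeddings of snowflakes into Euclidean spaces}\label{s4}

We first establish a tradeoff between dimension and distortion with two free
parameters. The main theorem then follows by choosing them.

\begin{proposition}\label{p-trade}
Let $(\cx,d)$ be a $K$-doubling metric space, $\ez\in(0,1/2]$,
$\eta\in[\ez/8,1/8]$, and $\sigma\in[2,1/\ez]$. Then $(\cx,d^{1-\ez})$ embeds
into $\rr^{N_\ast}$ with distortion $\Lambda$, where
$$
N_\ast\ls\eta^{-\omega}\log\frac1\eta
\left[\frac{\log(1/\ez)}{\log\sigma}\right]^2
\quad\text{and}\quad\Lambda\ls\sigma^3\ez^{-\frac12-5\eta}.
$$
\end{proposition}

Before proving it, we fix all the parameters. Let $\xi$ and $D$ be as in
\eqref{e-xi}, $\tau$ as in \eqref{e-tau}, and
$$
t:=\frac{32K^4}{\ez},\qquad
N:=\left\lceil D\log_2\frac1\eta\,\frac{\log t}{\log\sigma}\right\rceil,
\qquad M:=\left\lceil\frac{12\log t}{\log\sigma}\right\rceil.
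$$
Then $t\ge64K^4$, $1/\xi\le t$, and $\tau\ge t^{-3}$. Let $A:=\sigma^M$ and
$S:=\sqrt A$, so that $t^{12}\le A\le t^{13}$ and $S\ge t^6$. Let $L$ be the
least non-negative integer such that $A^{\ez2^L}\ge2$, and let
$$
T:=2^L\quad\text{and}\quad Q:=A^{\ez T}.
$$
If $L=0$, then $Q=A^\ez\le t^{13\ez}\ls1$. If $L\ge1$, then $Q<4$. Since
$M\le\log_2A$, we obtain in both cases
\begin{equation}\label{e-Q}
2\le Q\le\max\{4,S\},\quad Q\ls1,\quad T\le\frac1\ez,\quad\text{and}\quad
TM\le\frac{\log_2Q}{\ez}\ls\frac1\ez.
\end{equation}
In particular, $L\le\log_2t$. Since $\sigma^N\ge t^{D\log_2(1/\eta)}$ and
$D\ge15\omega$, we have
\begin{equation}\label{e-N}
\sigma^N\ge t^{15\omega}\quad\text{and}\quad\eta^{DL}\ge\sigma^{-N}.
\end{equation}
Finally, let $\beta:=2t/S$ and, for any $\ell\in\{0,\ldots,L\}$, let
$\lambda_\ell:=[\sqrt2\,(1+3\eta)]^\ell$. Then
\begin{equation}\label{e-beta}
1\le\lambda_\ell\le T\le t\quad\text{and}\quad
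L\beta\le2t^{-4}\le\frac\tau4.
\end{equation}

The following lemma treats $2^\ell$ consecutive scales at once. The map $G$
records what was built at coarser scales, and $H$ is the product of the
matrices that those scales impose on the present ones.

\begin{lemma}\label{l-block}
Let $(\cx,d)$ be a finite metric space satisfying \eqref{e-count}. Let
$r_0\in(0,\infty)$ and $r_j:=r_0A^{-j}$ for any $j\in\zz$. Let
$\ell\in\{0,\ldots,L\}$ and $k\in\zz$. Assume that $G:\ \cx\to\rr^N$ and
$H:\ \cx\to\rr^{N\times N}$ satisfy $\Lip(G)\le t+3t(L-\ell)$,
$$
\|H\|_\infty\le1,\quad\Lip(H)\le\frac1{r_k},\quad\text{and}\quad
\min_{x\in\cx}|\det H(x)|\ge\eta^{D(L-\ell)}.
$$
Then there exists a map $\Phi:\ \cx\to\rr^N$ such that
\begin{enumerate}
\item[{\rm(i)}] $\Lip(\Phi)\le\lambda_\ell$;
\item[{\rm(ii)}] $\|\Phi\|_\infty\le(\frac14+\ell\beta)r_k\le r_k$;
\item[{\rm(iii)}] for any $j\in\{k,\ldots,k+2^\ell-1\}$ and $x,\ y\in\cx$ with
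$r_j\le d(x,y)\le\sigma r_j$,
$$
|\Delta_{x,y}(G+H\Phi)|\ge(\tau-2\ell\beta)r_j.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\ell$. When $\ell=0$, the conclusion follows from
Proposition \ref{p-sep} with $r:=r_k$, because of \eqref{e-N} and
$t+3tL\le4t^2$.

Let $\ell\ge1$ and assume that the lemma holds for $\ell-1$. Let
$$
k':=k+2^{\ell-1},\qquad\rho:=Sr_{k'}=\frac{r_{k'-1}}{S},\qquad
\lambda:=\lambda_{\ell-1}.
$$
By \eqref{e-beta} and $1/S\le\xi$, we have
\begin{equation}\label{e-rho}
r_{k'}\le\xi\lambda\rho\le t\rho=\frac\beta2\,r_{k'-1}\le\frac\beta2\,r_k.
\end{equation}

We first treat the coarse half of the scales. The pair $(G,H)$ also satisfies
the assumptions of the lemma for $(\ell-1,k)$. Let $\Phi_1$ be the resulting
map. Applying Proposition \ref{p-merge} to $\Phi_1$, with the above $\lambda$
and $\rho$, we obtain maps $\wz\Phi_1$ and $W$. By Proposition
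\ref{p-merge}(i) and \eqref{e-rho},
$$
\|\wz\Phi_1\|_\infty\le\left(\frac14+\ell\beta\right)r_k\le r_k
\quad\text{and}\quad\Lip(\wz\Phi_1)\le2t.
$$

We now turn to the fine half. Define $G_2:=G+H\wz\Phi_1$ and $H_2:=HW$. From
\eqref{e-prod} and Proposition \ref{p-merge}(ii), it follows that
\begin{align*}
\Lip(G_2)&\le t+3t(L-\ell)+2t+1\le t+3t(L-\ell+1),\\
\Lip(H_2)&\le\frac1{r_k}+\frac{4K^4}{\rho}
\le\left(\frac1A+\frac{4K^4}{S}\right)\frac1{r_{k'}}\le\frac1{r_{k'}},
\end{align*}
and that $\|H_2\|_\infty\le1$ and $|\det H_2|\ge\eta^{D(L-\ell+1)}$ on $\cx$.
Thus, $(G_2,H_2)$ satisfies the assumptions of the lemma for $(\ell-1,k')$.
Let $\Phi_2$ be the resulting map, and define
$$
\Phi:=\wz\Phi_1+W\Phi_2.
$$

We have $\Lip(\Phi_2)\le\lambda$ and, by \eqref{e-rho},
$\|\Phi_2\|_\infty\le r_{k'}\le\xi\lambda\rho$. Hence, Proposition
\ref{p-merge}(iii) gives (i). Moreover,
\begin{equation}\label{e-move}
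\|\Phi-\Phi_1\|_\infty\le2\xi\lambda\rho\le\beta r_{k'-1},
\end{equation}
which implies (ii).

It remains to check (iii). If $j\ge k'$, then (iii) follows from the choice of
$\Phi_2$, because $G+H\Phi=G_2+H_2\Phi_2$. If $j\le k'-1$, then
$r_{k'-1}\le r_j$, and the choice of $\Phi_1$ together with \eqref{e-move}
gives
$$
|\Delta_{x,y}(G+H\Phi)|\ge[\tau-2(\ell-1)\beta]r_j-2\beta r_{k'-1}
\ge(\tau-2\ell\beta)r_j.
$$
This completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-trade}]
Assume first that $\cx$ is a finite metric space satisfying \eqref{e-count}.
Fix $i\in\{0,\ldots,M-1\}$. For any $j,\ m\in\zz$, let
$$
r_j:=\sigma^iA^{-j}\quad\text{and}\quad R_m:=r_{mT}.
$$
Then $R_{m+1}^{-\ez}=QR_m^{-\ez}$ and $R_{m+1}^{1-\ez}\le R_m^{1-\ez}/2$.
Choose $m_0\in\zz$ such that $R_{m_0}>\diam\cx$.

We construct maps $\Phi_m:\ \cx\to\rr^N$, $m\ge m_0$, one after another, with
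$\Lip(\Phi_m)\le\lambda_L$ and $\|\Phi_m\|_\infty\le R_m$. Once the maps with
index less than $m$ are known, let
$$
G_m:=R_m^\ez\sum_{\nu=m_0}^{m-1}R_\nu^{-\ez}\Phi_\nu.
$$
Since $Q\ge2$, we have $\Lip(G_m)\le\lambda_L\le t$. We let $\Phi_m$ be the map
given by Lemma \ref{l-block} with $\ell:=L$, $k:=mT$, $G:=G_m$, and $H:=I$.
Now define
$$
F_i:=\sum_{m=m_0}^\infty R_m^{-\ez}\Phi_m.
$$
This series converges uniformly. For any $m\ge m_0$ and $x,\ y\in\cx$, we cut
the difference of $F_i$ after the $m$-th term:
$$
\Delta_{x,y}F_i=R_m^{-\ez}\Delta_{x,y}(G_m+\Phi_m)
+\sum_{\nu=m+1}^\infty R_\nu^{-\ez}\Delta_{x,y}\Phi_\nu
=:{\rm Y}_1+{\rm Y}_2.
$$
The regularity of the coarse terms and the size of the fine terms give
\begin{equation}\label{e-split}
|{\rm Y}_1|\le2\lambda_LR_m^{-\ez}d(x,y)\quad\text{and}\quad
|{\rm Y}_2|\le4R_{m+1}^{1-\ez}.
\end{equation}

We first prove an upper bound. Given $x\ne y$, choose $m\ge m_0$ such that
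$R_{m+1}\le d(x,y)<R_m$. Then \eqref{e-split} implies that
\begin{equation}\label{e-up}
|\Delta_{x,y}F_i|\le6\lambda_L[d(x,y)]^{1-\ez}.
\end{equation}

Next, we prove a lower bound for those $x$ and $y$ that satisfy
$r_j\le d(x,y)\le\sigma r_j$ for some $j\in\zz$. Choose $m$ such that
$mT\le j<(m+1)T$. Since $r_j<R_{m_0}$, we have $m\ge m_0$. By Lemma
\ref{l-block}(iii) and \eqref{e-beta},
$$
|{\rm Y}_1|\ge\frac\tau2R_m^{-\ez}r_j.
$$
On the other hand, $R_{m+1}\le r_j/A$ and, by \eqref{e-Q}, $Q/A\le1/S$. Thus,
\eqref{e-split} gives
$$
|{\rm Y}_2|\le4QR_m^{-\ez}R_{m+1}\le\frac4SR_m^{-\ez}r_j
\le\frac\tau4R_m^{-\ez}r_j.
$$
Since $r_j\ge d(x,y)/\sigma$ and
$R_m^{-\ez}=Q^{-1}R_{m+1}^{-\ez}\ge Q^{-1}[d(x,y)]^{-\ez}$, we conclude that
\begin{equation}\label{e-low}
|\Delta_{x,y}F_i|\ge\frac{\tau}{4Q\sigma}[d(x,y)]^{1-\ez}.
\end{equation}

Because $A=\sigma^M$, any positive number belongs to
$[\sigma^iA^{-j},\sigma^{i+1}A^{-j}]$ for some $i\in\{0,\ldots,M-1\}$ and
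$j\in\zz$. Hence, by \eqref{e-up} and \eqref{e-low}, the map
$$
F:=\frac{4Q\sigma}{\tau}(F_0,\ldots,F_{M-1}):\ \cx\to\rr^{NM}
$$
satisfies \eqref{e-dist} with $\Lambda:=24Q\sigma\tau^{-1}\lambda_L\sqrt M$.
By \eqref{e-Q}, we have $(1+3\eta)^L\le T^{5\eta}\le\ez^{-5\eta}$ and
$$
\Lambda\ls\sigma^3\sqrt{TM}\,(1+3\eta)^L\ls\sigma^3\ez^{-\frac12-5\eta}.
$$
Since $D\ls\eta^{-\omega}$ and $\log t\ls\log(1/\ez)$, the dimension
$N_\ast:=NM$ also satisfies the asserted bound.

Finally, let $\cx$ be any $K$-doubling space. Then $\cx$ has a dense sequence
$\{x_m\}_{m\in\nn}$. By Lemma \ref{l-count} and what we have just proved, each
set $\{x_1,\ldots,x_m\}$ admits a map into $\rr^{N_\ast}$ that satisfies
\eqref{e-dist} and vanishes at $x_1$, with $N_\ast$ and $\Lambda$ independent
of $m$. A diagonal subsequence of these maps converges at every point of the
sequence. The limit satisfies \eqref{e-dist} there and extends to $\cx$ by
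continuity. This proves Proposition \ref{p-trade}.
\end{proof}

Two choices of $\eta$ and $\sigma$ now yield the main result.

\begin{theorem}\label{t-main}
Let $K\in[2,\infty)$ and $\omega:=\log_2K$. There exists a positive constant
$C$, depending only on $K$, such that the following assertions hold for any
$K$-doubling metric space $(\cx,d)$ and any $\ez\in(0,1/2]$.
\begin{enumerate}
\item[{\rm(i)}] If $\theta\in(1/2,1]$, then $(\cx,d^{1-\ez})$ embeds into
$\rr^N$ with distortion $C\ez^{-\theta}$ for some
$N\le C(\theta-\frac12)^{-\omega-3}$.
\item[{\rm(ii)}] The snowflake $(\cx,d^{1-\ez})$ embeds into $\rr^N$ with
distortion $C\ez^{-1/2}$ for some $N\le C[\log_2(1/\ez)]^{\omega+3}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), let $\delta:=(\theta-\frac12)/8$, and apply Proposition \ref{p-trade}
with $\eta:=\max\{\delta,\ez/8\}$ and $\sigma:=\max\{2,\ez^{-\delta}\}$. Then
$\log(1/\ez)/\log\sigma\le1/\delta$, so the dimension is
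$\ls\delta^{-\omega-2}\log(1/\delta)\ls\delta^{-\omega-3}$. Since
$\ez^{-\ez}$ is bounded, the distortion is
$\ls\ez^{-3\delta}\ez^{-\frac12-5\delta}=\ez^{-\theta}$.

For (ii), take $\sigma:=2$ and $\eta:=[8\log_2(1/\ez)]^{-1}$. Then
$\eta\in[\ez/8,1/8]$ and $\ez^{-5\eta}=2^{5/8}$, and Proposition \ref{p-trade}
gives both bounds.
\end{proof}

\begin{remark}
\begin{enumerate}
\item[(i)] When $K$ is larger than an absolute constant, there are
$K$-doubling spaces whose $(1-\ez)$-snowflakes require distortion at least a
constant multiple of $\ez^{-1/2}$ in Hilbert space; see \cite{lmn05,nn12}.
Thus, Theorem \ref{t-main}(i) fails for any $\theta<1/2$, whatever the
dimension, and the distortion in Theorem \ref{t-main}(ii) has the optimal
order.
\item[(ii)] The dimension in Theorem \ref{t-main}(i) tends to infinity as
$\theta\to1/2$, and we do not know whether this is necessary. Its dependence
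on $K$ is also much worse than the bound of order $\log K$ that \cite{nn12}
gives for $\theta>1$.
\end{enumerate}
\end{remark}

\section{Embeddings of finite doubling metric spaces}\label{s5}

In this section, we remove the snowflaking for finite spaces, with no
assumption on the ratio of the largest to the smallest distance. The device of
contracting very short distances is standard; see, for instance, \cite{m96}.

\begin{theorem}\label{t-fin}
Let $K\in[2,\infty)$ and $\theta\in(1/2,1]$. There exist an $N_0\in\nn$ and a
positive constant $C_0$, depending only on $K$ and $\theta$, such that any
$K$-doubling metric space $(\cx,d)$ with $n\ge2$ points embeds into
$\rr^{N_0}$ with distortion $C_0(\log_2n)^\theta$.
\end{theorem}

\begin{proof}
Let $C$ be as in Theorem \ref{t-main}, and let
$N:=\lceil C(\theta-\frac12)^{-\omega-3}\rceil$ and
$\Lambda:=16C(\log_2n)^\theta$. We may assume that $n\ge4$ and
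$n\ge32\sqrt N\Lambda$. Indeed, the remaining values of $n$ are bounded in
terms of $K$ and $\theta$, and the map $x\mapsto(d(x,y))_{y\in\cx}$ embeds
$\cx$ into $\rr^n$ with distortion $\sqrt n$.

Let $\ez:=1/\log_2n$, so that $n^\ez=2$. By Theorem \ref{t-main}(i), there
exists an $F:\ \cx\to\rr^N$ satisfying \eqref{e-dist} with the constant
$\Lambda/16$. For any $m\in\zz$, let $R_m:=n^{-2m}$.

Fix $m\in\zz$, and let $u:=R_{m+2}$ and $f=(f_1,\ldots,f_N):=R_m^\ez F$. Since
$(R_m/u)^\ez=16$, we have, for any $x,\ y\in\cx$,
$$
|\Delta_{x,y}f|\le\Lambda\max\{d(x,y),u\}.
$$
Moreover, $|\Delta_{x,y}f|\ge d(x,y)$ whenever $d(x,y)\le R_m$. Let $d_m(x,y)$
be the minimum of $\sum_l[d(x_{l-1},x_l)-u]_+$ over all chains in $\cx$ from
$x$ to $y$. Then $d_m$ is a pseudo-metric, $d_m\le d$, and $d_m(x,y)=0$ when
$d(x,y)\le u$. It suffices to consider chains without repeated points, so
$d\le d_m+nu$. Consequently, $|\Delta_{x,y}f|\le\Lambda[d_m(x,y)+nu]$.

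For any $i\in\{1,\ldots,N\}$ and $x\in\cx$, define
$$
g_i(x):=\min_{y\in\cx}\left[f_i(y)+\Lambda d_m(x,y)\right].
$$
Then $|\Delta_{x,y}g_i|\le\Lambda d_m(x,y)$ and $f_i-\Lambda nu\le g_i\le f_i$.
Thus, if $R_{m+1}\le d(x,y)\le R_m$, then $g:=(g_1,\ldots,g_N)$ satisfies
$$
|\Delta_{x,y}g|\ge d(x,y)-\sqrt N\Lambda nu
\ge\left(1-\frac{\sqrt N\Lambda}{n}\right)d(x,y)\ge\frac{d(x,y)}2.
$$
To make this map bounded, let $P:=\Lambda R_m$ and
$$
\Gamma_m:=\left(P\cos\frac{g_i}{P},\ P\sin\frac{g_i}{P}\right)_{i=1}^N:\
\cx\to\rr^{2N}.
$$
When $d(x,y)\le R_m$, we have $|\Delta_{x,y}g_i|\le P$ for any $i$, and hence
$|\Delta_{x,y}\Gamma_m|\ge|\Delta_{x,y}g|/2$. Altogether,
\begin{enumerate}
\item[(a)] $|\Delta_{x,y}\Gamma_m|\le\sqrt N\Lambda\min\{d(x,y),2R_m\}$ for
any $x,\ y\in\cx$;
\item[(b)] $\Delta_{x,y}\Gamma_m=0$ when $d(x,y)\le R_{m+2}$;
\item[(c)] $|\Delta_{x,y}\Gamma_m|\ge d(x,y)/4$ when
$R_{m+1}\le d(x,y)\le R_m$.
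\end{enumerate}

Fix $x_0\in\cx$. Let $E_0$ and $E_1$ be the sums of $\Gamma_m-\Gamma_m(x_0)$
over all even and over all odd $m\in\zz$, respectively. Both series converge
by (a) and (b). Let $x\ne y$ and choose $m$ such that
$R_{m+1}\le d(x,y)\le R_m$. By (b), $\Delta_{x,y}\Gamma_\nu=0$ for any
$\nu\le m-2$. By (a),
$$
\sum_{\nu=m+2}^\infty|\Delta_{x,y}\Gamma_\nu|\le4\sqrt N\Lambda R_{m+2}
\le\frac{4\sqrt N\Lambda}{n^2}d(x,y)\le\frac{d(x,y)}8.
$$
The indices $m-1$ and $m+1$ do not have the parity of $m$. Therefore, by (c)
and (a),
$$
\frac{d(x,y)}8\le|\Delta_{x,y}(E_0,E_1)|\le4\sqrt N\Lambda\,d(x,y).
$$
Thus, $8(E_0,E_1)$ embeds $\cx$ into $\rr^{4N}$ with distortion
$32\sqrt N\Lambda$, which proves Theorem \ref{t-fin}.
\end{proof}

\begin{remark}
By the lower bound in \cite{gkl03}, Theorem \ref{t-fin} fails for any
$\theta<1/2$ when $K$ is larger than an absolute constant. The case $\theta>1$
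is due to Abraham et al.\ \cite{abn08}.
\end{remark}

\end{document}
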